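\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{hypothesis*}{Hypothesis}
\def\A{\mathbb{A}}
\def\Q{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\GG{\mathbb{G}}
\def\o{\mathfrak{o}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\cZ{\mathcal{Z}}
\def\<{\langle}
\def\>{\rangle}
\def\Ad{\operatorname{Ad}}
\def\GL{\operatorname{GL}}
\def\GSp{\operatorname{GSp}}
\def\Res{\operatorname{Res}}
\def\tr{\operatorname{tr}}
\def\sgn{\operatorname{sgn}}
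\def\Fr{\operatorname{Fr}}

\title[Petersson norms for $E_6$ and $E_7$]{On Petersson norms of generic cusp forms of CM type and the Lapid--Mao conjecture for $E_6$ and $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Lapid--Mao conjecture for an infinite family of cuspidal representations of the quasi-split adjoint groups of type ${}^2E_6$ and $E_7$ over number fields. The representations are attached to regular Hecke characters of a quadratic extension. We assume that the extension splits at the bad places, which can always be arranged by a quadratic base change. For $E_8$ we obtain the same formula, provided that no cusp form on the group or on a Levi subgroup imitates the corresponding Eisenstein series.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Hecke and Maass attached a cusp form $f$ to a Hecke character $\mu$ of a quadratic field. The Petersson norm of $f$ is an elementary multiple of
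\[
L(1,f,\Ad)=L(1,\eta)\,L(1,\mu/\mu'),
\]
where $\eta$ is the quadratic character of the field and $\mu'$ is the Galois conjugate of $\mu$.

Now let $G$ be a quasi-split adjoint group over a number field $F$, and let $\pi$ be a globally generic cuspidal representation of $G(\A)$. Take $f=\bigotimes_v f_v\in\pi$ with Whittaker coefficient $1$. For the Tamagawa measure, the conjecture of Lapid and Mao \cite{LM15} reads
\begin{equation}\label{E:LM}
\<f,f\>=|\cS_\pi|\cdot\frac{L^S(1,\pi,\Ad)}{\Delta_G^S}\cdot\prod_{v\in S}I_v(f_v)^{-1}.
\end{equation}
Here $\cS_\pi$ is the centralizer of the global parameter of $\pi$, the number $\Delta_G^S$ depends only on $G$ and $S$, and $I_v(f_v)$ is the Whittaker integral of a normalized matrix coefficient.

The conjecture and its variants are known for $\GL_n$ \cite{LM15} and, under local assumptions, for metaplectic groups \cite{LM17} and unitary groups (see e.g.~\cite{BPC}). For $\GSp_4$, Chen and Ichino \cite{CI} obtained an explicit formula by reduction to endoscopic forms, and Furusawa and Morimoto \cite{FM} proved the conjecture for tempered representations. Very recently it has been established, for representations tempered at infinity, for symplectic and even orthogonal groups by Lapid, Mao, and Morimoto \cite{LMM}, and for $G_2$ in \cite{G2}. These proofs rest on integral representations, descent, or theta correspondences which link $G$ to a general linear group. No such link is available for generic forms on $E_6$, $E_7$, or $E_8$. For these groups $L^S(s,\pi,\Ad)$ is not known in general to continue to $s=1$, and we know of no published case of \eqref{E:LM} over a number field.

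In this paper we prove \eqref{E:LM} for the analogues on $E_6$ and $E_7$ of the forms of Hecke and Maass. We describe the result for $E_7$ here; the general statement is Theorem \ref{T:main}.

\subsection{A formula for Petersson norms}

Let $G$ be split adjoint of type $E_7$, with split maximal torus $T$, and let $2\rho$ be the sum of the positive roots. Let $E/F$ be a quadratic extension with character $\eta$. Let $\chi$ be a unitary character of $T(E)\backslash T(\A_E)$ such that
\begin{equation}\label{E:CM}
\chi|_{T(\A)}=\eta\circ2\rho,\qquad \chi\circ\alpha^\vee\ \text{has infinite order for every root }\alpha.
\end{equation}
Then $\chi$ defines a homomorphism from the Weil group of $F$ to the normalizer of a maximal torus in $E_7(\mathbb C)$, whose centralizer has order $2^7$. It also defines an irreducible admissible representation $\pi_\chi$ of $G(\A)$ (see \S\,\ref{SS:CM}). We call $\pi_\chi$ a representation of CM type.

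\begin{thm}\label{T:intro}
There is a constant $p_0$ with the following property. Assume that every place of $F$ which does not split in $E$ is finite, has residue characteristic greater than $p_0$, and is unramified for $E$ and $\chi$. Then $\pi_\chi$ occurs in the generic cuspidal spectrum of $G$. If $f=\bigotimes_vf_v\in\pi_\chi$ has Whittaker coefficient $1$ and $S$ is large enough, then
\[
\<f,f\>=2^7\cdot\frac{L^S(1,\eta)^7\prod_{\alpha>0}L^S(1,\chi\circ\alpha^\vee)}{\prod_{d\in\{2,6,8,10,12,14,18\}}\zeta_F^S(d)}\cdot\prod_{v\in S}I_v(f_v)^{-1}.
\]
In other words, the Lapid--Mao conjecture holds for $\pi_\chi$.
\end{thm}

\begin{rmk}
Every triple $(F,E,\chi)$ satisfying \eqref{E:CM} meets the local assumption after a suitable quadratic extension of $F$ (Corollary \ref{C:bc}). We have not removed the assumption, which excludes $F=\Q$, and our $p_0$ is not explicit. The method says nothing about representations which are not of CM type.
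\end{rmk}

\begin{rmk}
The proof works for all simply laced types, except for one step in type $E_8$ (Proposition \ref{P:noCAP}). In that type our result is conditional. In types $A$ and $D$ it largely overlaps with the work quoted above.
\end{rmk}

\subsection{An outline of the proof}

Chen and Ichino compute the norm of an endoscopic form from the Siegel--Weil formula, by realizing the form as a theta lift. We replace the theta lift by a comparison of relative trace formulas. Let $X$ be the symmetric space $(\Res_{E/F}G)/G$. A test function $\Phi$ on $X(\A)$ gives a theta series $\Theta_\Phi$ on $G(E)\backslash G(\A_E)$. A test function $\varphi$ on $G(\A)$ gives a Poincar\'e series $\Theta_\varphi$ on $G(F)\backslash G(\A)$. There are three steps.
\begin{itemize}
\item
For matching test functions, $\Theta_\varphi$ and $\Theta_\Phi$ have the same Whittaker coefficient. For $\GL_n$ this is the comparison of Jacquet and Ye \cite{JY}, whose fundamental lemma was proved by Ng\^o \cite{Ngo} and Jacquet \cite{Jac}. In \S\,\ref{S:FL} we prove the version that we need.
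\item
We project $\Theta_\Phi$ to the Hecke eigenvalues of $\chi$ and show that the result is a single Eisenstein series. This is a formula of Siegel--Weil type, to which only the closed Borel orbit in $X$ contributes. The Whittaker coefficient of the Eisenstein series produces $\prod_{\alpha>0}L(1,\chi\circ\alpha^\vee)^{-1}$, and the volume of an anisotropic torus produces $(2L(1,\eta))^{-7}$. The product is $|\cS_\pi|^{-1}L(1,\pi,\Ad)^{-1}$. For $\GL_2$, the link between dihedral forms and this Eisenstein term goes back to \cite{Ye}, \cite{JY}.
\item
The comparison now computes a sum of inverse Petersson norms, over all generic $\pi$ with a given base change. Base change determines only the square of the Satake parameter $c_v$ at an inert place $v$. Using one more test function, we show that the average of $\tr\Ad(c_v)$ over these $\pi$ is $-7$. This is the least possible trace of an involution, so the sum has exactly one term.
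\end{itemize}

\section{Main result}

\subsection{Notation}

Let $H$ be a split adjoint simple group of type $A_r$, $D_r$, or $E_r$. Fix a pinning, with Borel subgroup $B=TN$, opposite unipotent subgroup $N^-$, root homomorphisms $x_\alpha$, and simple roots $\alpha_1,\dots,\alpha_r$. Let $\rho$ and $\rho^\vee$ be the half-sums of the positive roots and coroots, $\theta$ the highest coroot, $h$ the Coxeter number, and $e_1,\dots,e_r$ the exponents. Thus $\<\rho,\theta\>=h-1$. Let $u_i:N\to\GG_a$ be the coordinate along $\alpha_i$, and put $u=\sum_iu_i$.

Let $w_0$ be the longest element of the Weyl group, $\dot w$ its Tits representative, and $\epsilon=\rho^\vee(-1)$. These are commuting involutions in $H$. Let $\delta$ be the pinned automorphism which acts on the roots as $-w_0$. Let $\iota$ be the transposition, that is, the anti-involution which fixes $T$ and exchanges $x_{\alpha_i}(c)$ and $x_{-\alpha_i}(c)$. Then
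\begin{equation}\label{E:iota}
\iota\delta(g)=\dot wg^{-1}\dot w.
\end{equation}

Let $E/F$ be a quadratic extension of number fields, with conjugation $z\mapsto\bar z$ and quadratic character $\eta$. Put $\A=\A_F$. Let $G$ be the quasi-split group over $F$ with $G_E=H_E$ and
\[
G(F)=\{g\in H(E)\mid\delta(\bar g)=g\}.
\]
It is split in types $E_7$ and $E_8$, and of type ${}^2E_6$ if $H$ is of type $E_6$. We write $T_G$ and $N_G$ for the forms of $T$ and $N$ in $G$; the symbols $T(F)$, $N(\A)$, etc.\ refer to the split forms. On $G$, the maps $\iota,\delta,u$ and the elements $\dot w,\epsilon$ are defined over $F$.

Fix a non-trivial character $\psi$ of $F\backslash\A$. We denote by $\psi_N$ both the character $\psi\circ u$ of $N_G(\A)$ and the character $\psi\circ\tr_{E/F}\circ u$ of $N(\A_E)$. The Whittaker coefficient of a function $f$ on $G(F)\backslash G(\A)$ is
\[
W(f)=\int_{N_G(F)\backslash N_G(\A)}f(n)\overline{\psi_N(n)}\,dn,
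\]
and similarly for functions on $H(E)\backslash H(\A_E)$. As in \cite{LM15}, the generic cuspidal spectrum is the orthogonal complement, in the space of cusp forms, of the forms all of whose translates are killed by $W$. It is multiplicity free.

\subsection{Measures}

We give $F_v$ the self-dual measure for $\psi_v$. On $G(F_v)$, $N_G(F_v)$, and the other unipotent groups we take the measures defined by a Chevalley basis. Their products are the Tamagawa measures, and $\<f,f\>$ is taken for the Tamagawa measure. If $v$ is unramified in $E$ and $\psi_v$ has order zero, then $N_G(\o_v)$ has volume $1$ and $G(\o_v)$ has volume $\Delta_{G,v}^{-1}$, where
\[
\Delta_{G,v}=\prod_{i=1}^rL(e_i+1,\eta_v^{e_i+1}),\qquad\Delta_G^S=\prod_{v\notin S}\Delta_{G,v}.
\]
Spherical Hecke operators and their Satake transforms are normalized by giving the maximal compact subgroup volume $1$.

\subsection{Representations of CM type}\label{SS:CM}

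Let $\chi$ satisfy \eqref{E:CM}. For example, one can take $\chi=\mu\circ2\rho$, where $\mu$ is a Hecke character of $E$ of infinite order extending $\eta$. Class field theory turns $\chi$ into a homomorphism $W_E\to\hat T$. Choose $\tau\in W_F\smallsetminus W_E$, and let $\hat w$ be the Tits representative of $w_0$ in $\hat G$. The element $\hat w\rtimes\tau$ of ${}^LG=\hat G\rtimes\operatorname{Gal}(E/F)$ inverts $\hat T$, and its square is the central element $2\rho(-1)$. By the first condition in \eqref{E:CM}, our homomorphism therefore extends to
\[
\Psi_\chi:W_F\longrightarrow{}^LG,\qquad\Psi_\chi(\tau)=\hat w\rtimes\tau.
\]
By the second condition, the centralizer of $\Psi_\chi(W_E)$ is $\hat T$. Hence the centralizer of $\Psi_\chi$ is $\hat T[2]$, of order $2^r$. Moreover
\begin{equation}\label{E:Ad}
L(s,\Ad\circ\Psi_\chi)=L(s,\eta)^r\prod_{\alpha>0}L(s,\chi\circ\alpha^\vee).
\end{equation}
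This function is finite and non-zero at $s=1$. It is positive there, as its Euler factors are positive for $s\geq 1$.

Let $p_0$ be the constant of Proposition \ref{P:FL} below; it depends only on $H$. We assume:
\begin{equation}\label{E:split}
\begin{gathered}
\text{every place of $F$ which does not split in $E$ is finite, has residue}\\
\text{characteristic greater than $p_0$, and is unramified for $E$ and $\chi$.}
\end{gathered}
\end{equation}
Define $\pi_\chi=\bigotimes_v\pi_{\chi,v}$ as follows. If $v$ is inert, then $\pi_{\chi,v}$ is the spherical representation with Satake parameter $\hat w\rtimes\tau$. If $v$ splits, we fix an identification $E_v=F_v\times F_v$ and write $\chi_v=(\chi_{1,v},\chi_{1,v}^{-1})$. The first coordinate identifies $G(F_v)$ with $H(F_v)$, and $\pi_{\chi,v}$ is the generic constituent of the unitary principal series $I(\chi_{1,v})$. Thus $L^S(s,\pi_\chi,\Ad)$ is given by \eqref{E:Ad}.

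At a split place, the inner product and the Jacquet functional on $I(\chi_{1,v})$ are
\[
\<f,f'\>=\int_{N(F_v)}f(\dot wn)\overline{f'(\dot wn)}\,dn,\qquad\cW_v(f)=\int_{N(F_v)}f(\dot wn)\overline{\psi_N(n)}\,dn,
\]
the latter being defined by analytic continuation. The local factor $I_v(f)$ of Lapid and Mao is the regularized integral of $\<\pi_v(n)f,f\>\<f,f\>^{-1}\overline{\psi_N(n)}$ over $N_G(F_v)$. By \cite[\S\,2]{LM15},
\begin{equation}\label{E:Iv}
I_v(f)=\frac{|\cW_v(f)|^2}{\<f,f\>}\quad\text{if $v$ splits},\qquad
I_v(f)=\frac{\Delta_{G,v}}{L(1,\pi_v,\Ad)}\quad\text{for unramified data.}
\end{equation}

\subsection{Main result}

We need the following analogue of the classification theorem of Jacquet and Shalika.

\begin{hypothesis*}[H]
Let $M$ be a standard Levi subgroup of $H$, possibly $H$ itself, and $\sigma$ a cuspidal representation of $M(\A_E)$. Suppose that the Satake parameters of $\sigma$ and $\chi$ are conjugate in $\hat G$ at almost all places. Then $M=T$, and $\sigma$ is a Weyl conjugate of $\chi$.
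\end{hypothesis*}

\begin{prop}\label{P:noCAP}
If $H$ is not of type $E_8$, then {\rm(H)} holds for every $\chi$ satisfying \eqref{E:CM}.
\end{prop}

We prove this in \S\,\ref{S:CAP}.

\begin{thm}\label{T:main}
Let $\chi$ satisfy \eqref{E:CM} and \eqref{E:split}. If $H$ is of type $E_8$, assume {\rm(H)}. Then $\pi_\chi$ occurs in the generic cuspidal spectrum of $G$. For $f=\bigotimes_vf_v\in\pi_\chi$ with $W(f)=1$, and any sufficiently large finite set $S$ of places,
\[
\<f,f\>=2^r\cdot\frac{L^S(1,\pi_\chi,\Ad)}{\Delta_G^S}\cdot\prod_{v\in S}I_v(f_v)^{-1}.
\]
\end{thm}

\begin{corollary}\label{C:bc}
Assume that $H$ is not of type $E_8$. Let $E_0/F_0$ be any quadratic extension of number fields, and let $\chi_0$ satisfy \eqref{E:CM}. Then there are infinitely many quadratic extensions $F/F_0$ such that $\Psi_{\chi_0}|_{W_F}$ is the parameter of a globally generic cuspidal representation satisfying \eqref{E:LM}.
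\end{corollary}

\begin{proof}
Let $S_0$ consist of the places of $F_0$ which are archimedean, have residue characteristic at most $p_0$, or are ramified for $E_0$ or $\chi_0$. Choose $F\neq E_0$ with $F_v\simeq E_{0,v}$ for all $v\in S_0$. Then $E=E_0F$ and $\chi=\chi_0\circ\mathrm N_{E/E_0}$ satisfy \eqref{E:CM} and \eqref{E:split}.
\end{proof}

Since $G$ is adjoint, changing $\psi$ amounts to a conjugation by $T_G(F)$ and does not affect the theorem. By Hecke's theorem the class of the different of $F$ is a square, so it lies in the kernel of $\eta$ and contains a split prime. Hence we may and do assume that $\psi_v$ has order zero at every inert place.

\section{Kloosterman integrals}\label{S:Kl}

In this section $F$ is a local or global field of characteristic zero or greater than $p_0$, and $E$ is an \'etale quadratic $F$-algebra.

\subsection{The symmetric space}

Put $\tilde H=(H_{\rm sc}\times\GG_m)/\{(z,\rho(z)^{-1})\}$, where $z$ runs over the center of $H_{\rm sc}$. This is a central extension of $H$ by $\GG_m$, and its maximal torus has the character $\tilde\rho(t,s)=\rho(t)s$. Extend $\iota$ and $\delta$ to $\tilde H$, trivially on $\GG_m$, and put $g^*=\iota\delta(\bar g)$. Let
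\[
X=\{x\in\Res_{E/F}H\mid x^*=x\},\qquad\tilde X=\{x\in\Res_{E/F}\tilde H\mid x^*=x\},
\]
with the actions $x\cdot g=g^*xg$. Then $\tilde X$ is a $\GG_m$-torsor over $X$. By \eqref{E:iota}, the map $x\mapsto y=\dot wx$ identifies $X$ with $\{y\mid\bar yy=1\}$, and the action becomes $y\mapsto\bar g^{-1}yg$. In particular, the stabilizer of $\dot w\in X(F)$ is $H$. Fix a lift $x_0\in\tilde X(F)$ of $\dot w$.

Let $F$ be local. Let $\cS(X(F))$ be the space of functions $\Phi$ on $\tilde X(F)$ with $\Phi(zx)=\eta(z)\Phi(x)$ for $z\in F^\times$, which are Schwartz as sections over $X(F)$. The central subgroup $E^\times$ of $\tilde H(E)$ acts on $\tilde X(F)$ through norms. Hence $H(E)$ acts on $\cS(X(F))$, by $(g\cdot\Phi)(x)=\Phi(x\cdot g)$. If $\tilde t\in\tilde H(F)$ lifts $t\in T(F)$, then $x_0\cdot\tilde t=zx_0$ with $z=\tilde\rho(\tilde t)^2\cdot2\rho(t)^{-1}$. Therefore
\begin{equation}\label{E:torus}
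\Phi(x_0\cdot tg)=\eta(2\rho(t))\,\Phi(x_0\cdot g)\qquad(t\in T(F)).
\end{equation}

For $a\in T_G(F)$, let $\tilde a\in\tilde X(F)$ be its lift with $\tilde\rho(\tilde a)=1$. For $\varphi\in\cS(G(F))$ and $\Phi\in\cS(X(F))$, define
\[
\Omega(\varphi,a)=\int_{N_G(F)^2}\varphi(\iota(n')an)\overline{\psi_N(n'n)}\,dn'\,dn,\qquad
\Omega(\Phi,a)=\int_{N(E)}\Phi(\tilde a\cdot n)\overline{\psi_N(n)}\,dn.
\]
We say that $\varphi$ and $\Phi$ match if these agree for all $a$. If $E=F\times F$, the first coordinate identifies $\cS(X(F))$ with $\cS(G(F))$, and every function matches itself.

\subsection{The fundamental lemma}

Let $F$ be non-archimedean, with ring of integers $\o$, uniformizer $\varpi$, and residue field $\FF_q$. Assume that $E$ is unramified and $\psi$ has order zero. Let $\cH_E$ and $\cH_F$ be the spherical Hecke algebras of $H(E)$ and $G(F)$, and $b:\cH_E\to\cH_F$ the base change homomorphism. We let $G(F)$ act on $\cS(G(F))$ by right translation. If $E$ is split, then $\xi\cdot\varphi=b(\xi)\cdot\varphi$ for $\xi\in\cH_E$ and $\varphi\in\cH_F$.

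Suppose that $E$ is a field. Let $\varphi_0$ and $\varphi_\theta$ be the elements of $\cH_F$ with Satake transforms
\[
\hat\varphi_0(c)=1,\qquad\hat\varphi_\theta(c)=(-1)^hq^{h-1}\tr\Ad(c).
\]
For $x\in\tilde H(\o_E)\varpi^{\nu}\tilde H(\o_E)$ with $\nu$ antidominant, put $\sgn(x)=(-1)^{\<\tilde\rho,\nu\>}$. Let $\mathbb I_\lambda$ be the characteristic function of $X(F)\cap H(\o_E)\varpi^\lambda H(\o_E)$. Define elements of $\cS(X(F))$ by
\[
\Phi_0=\sgn\cdot\,\mathbb I_0,\qquad\Phi_\theta=\sgn\cdot\left(\mathbb I_\theta+(-1)^{h-1}\kappa\,\mathbb I_0\right),\qquad\text{where }\kappa=\sum_{i=1}^rq^{e_i-1}.
\]

\begin{prop}\label{P:FL}
There is a constant $p_0$, depending only on $H$, such that the following holds in residue characteristic greater than $p_0$. Let $\lambda\in\{0,\theta\}$.
\begin{enumerate}
\item For every $\xi\in\cH_E$, the functions $b(\xi)\cdot\varphi_\lambda$ and $\xi\cdot\Phi_\lambda$ match.
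\item $\displaystyle\int_{N(F)\backslash N(E)}\Phi_\lambda(x_0\cdot n)\,dn=\sgn(x_0)\,\hat\varphi_\lambda(\hat w\rtimes\tau)$.
\end{enumerate}
\end{prop}

We prove this in \S\,\ref{S:FL}. Note that $\tr\Ad(\hat w\rtimes\tau)=-r$.

\subsection{The global comparison}

Let $F$ be global and $E$ a field. We consider adelic test functions $\varphi$ and $\Phi$ which equal $\varphi_0$ and $\Phi_0$ almost everywhere; at a split place both symbols mean the unit of $\cH_F$. Put
\[
\Theta_\varphi(g)=\int_{N_G(F)\backslash N_G(\A)}\sum_{\gamma\in G(F)}\varphi(\iota(n)\gamma g)\overline{\psi_N(n)}\,dn,\qquad
\Theta_\Phi(g)=\sum_{x\in F^\times\backslash\tilde X(F)}\Phi(x\cdot g).
\]
The first function is rapidly decreasing on $G(F)\backslash G(\A)$, together with its derivatives. The second has uniform moderate growth on $H(E)\backslash H(\A_E)$.

\begin{lemma}\label{L:RTF}
Suppose that $\varphi$ and $\Phi$ match at every place, and are supported in $N^-TN$ at one split place. Then
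\[
W(\Theta_\varphi)=\sum_{a\in T_G(F)}\Omega(\varphi,a)=\sum_{a\in T_G(F)}\Omega(\Phi,a)=W(\Theta_\Phi).
\]
\end{lemma}

\begin{proof}
Only rational points of the big cell contribute. Those of $G$ are uniquely of the form $\iota(n')an$, and those of $X$ are uniquely of the form $a\cdot n$. Unfolding gives the outer equalities, which do not use the matching.
\end{proof}

\section{A formula of Siegel--Weil type}

We return to the setting of Theorem \ref{T:main}. By Proposition \ref{P:noCAP}, (H) holds. Let $S$ be a finite set of split places, which contains the archimedean places and those where $\chi$ is ramified or $\psi_v$ has non-zero order. Let $\cH^S_E$ be the spherical Hecke algebra of $H(\A_E)$ outside $S$. All archimedean test functions are taken to be finite under a maximal compact subgroup on both sides.

\subsection{Isolation of the Eisenstein series}

Let $I(\chi)$ be the principal series of $H(\A_E)$. Let $L^2_\chi$ be the component of $L^2(H(E)\backslash H(\A_E))$ attached to the cuspidal datum $(T,\chi)$.

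\begin{prop}\label{P:isol}
Let $K$ be a compact open subgroup of the finite part of $H(\A_E)$, equal to $H(\o_{E_v})$ outside $S$, with $I(\chi)^K\neq0$. For every $\xi_\infty\in\cS(H(E_\infty))$ there is $\xi\in\cS(H(E_\infty))\otimes\cH_E^S$ which acts on $I(\chi)^K$ as $\xi_\infty$ and maps $L^2(H(E)\backslash H(\A_E))^K$ into $L^2_\chi$.
\end{prop}

\begin{proof}
We use the isolation theorem for cuspidal components of \cite[\S\,3]{BLZZ}, of which \cite[Theorem 1.3]{BLZZ} is the case of $\GL_n$. It provides a multiplier $\mu$, which is a finite sum of products of an archimedean multiplier and an element of $\cH_E^S$, with two properties. First, $\mu$ takes the value $1$ at the infinitesimal character and Hecke eigenvalues of $I(\chi)$. Second, $\mu\star\xi_\infty$ kills the component of every cuspidal datum $(M,\sigma)$ which has no twist nearly equivalent to $I(\chi)$. By (H), only $L^2_\chi$ survives, and we take $\xi=\mu\star\xi_\infty$.
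\end{proof}

\subsection{The identity}

We give $T(F_v)\backslash T(E_v)$ the measure for which its maximal compact subgroup has volume $1$ if $v\notin S$, and the measure $\prod_idt_i/|t_i|$ on $(F_v^\times)^r$ if $v\in S$. The torus $\Res_{E/F}\GG_m/\GG_m$ has Tamagawa number $2$. Hence the compact group $T(\A)T(E)\backslash T(\A_E)$ has volume $(2L^S(1,\eta))^r$. Let $\delta_B$ be the modulus character of $B(\A_E)$, and put
\begin{equation}\label{E:section}
\cF_\Phi(g)=\frac1{(2L^S(1,\eta))^r}\int_{T(\A)\backslash T(\A_E)}\int_{N(\A)\backslash N(\A_E)}\Phi(x_0\cdot ntg)\,(\chi\delta_B^{1/2})(t)^{-1}\,dn\,dt.
\end{equation}
This is well defined by \eqref{E:torus} and \eqref{E:CM}, and it converges because the orbit is closed. The map $\Phi\mapsto\cF_\Phi$ is an intertwining map to $I(\chi)$. For $\cF\in I(\chi)$, let $\mathcal E(\cF,s)$ be the Borel Eisenstein series. It is holomorphic at $s=0$, where we denote its value by $\mathcal E(\cF)$.

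\begin{prop}\label{P:SW}
Let $\Phi=\xi\cdot\Phi_1$, where $\Phi_1$ is $K$-invariant and $\xi$ is as in Proposition \ref{P:isol}. Then $\Theta_\Phi=\mathcal E(\cF_\Phi)$.
\end{prop}

\begin{proof}
By Proposition \ref{P:isol}, $\Theta_\Phi$ is orthogonal to the pseudo-Eisenstein series of all cuspidal data other than $(T,\chi)$. Let $\Theta_N$ be its constant term along $N$. For a Weyl conjugate $\chi'$ of $\chi$, let $\Theta^{\chi'}(g)$ be the average of $\Theta_N(tg)\chi'(t)^{-1}$ over $t\in T(E)\backslash T(\A_E)^1$. Note that $\chi'$ also satisfies \eqref{E:CM}. We compute $\Theta^{\chi'}$ by decomposing $X(F)$ into $B(E)$-orbits. Each orbit contains a point $y$ normalizing $T$, whose image $w$ in the Weyl group satisfies $w^2=1$ (see \cite[\S\,4]{LR}). If $T_yN_y$ is its stabilizer and $\tilde y\in\tilde X(F)$ is a lift, the orbit contributes to $\Theta_N(g)$ the term
\begin{equation}\label{E:orbit}
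\sum_{t\in T_y(F)\backslash T(E)}\int_{N_y(\A)\backslash N(\A_E)}\Phi(\tilde y\cdot ntg)\,dn.
\end{equation}

Suppose that $w\neq1$. Then $w\alpha=-\alpha$ for some root $\alpha$, and $T_y$ contains $\alpha^\vee(\mathrm U_1)$, where $\mathrm U_1$ is the norm one torus. This torus has no non-trivial $F$-rational character, so it fixes $\tilde y$ and preserves $dn$. Thus \eqref{E:orbit} is left invariant under $\alpha^\vee(\mathrm U_1(\A))$. The character $\chi'\circ\alpha^\vee$ is trivial on $\A^\times$ and has infinite order, so it is non-trivial on $\mathrm U_1(\A)$. Hence the orbit does not contribute to $\Theta^{\chi'}$.

By Hilbert's Theorem 90, the only orbit with $w=1$ is that of $x_0$. Since $T(\A_E)=T(\A)T(\A_E)^1$, unfolding \eqref{E:orbit} shows that $\Theta^{\chi'}$ is given by \eqref{E:section} with $\chi'$ in place of $\chi$. In particular $\Theta^{\chi'}\in I(\chi')$ and $\Theta^\chi=\cF_\Phi$.

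If $z$ lies in the kernel of the infinitesimal character of $I(\chi)$, it follows that $z\Theta_\Phi$ is orthogonal to all pseudo-Eisenstein series, and so vanishes \cite[I.3.4]{MW}. Thus $\Theta_\Phi$ is an automorphic form, with cuspidal support the class of $(T,\chi)$. By Franke's theorem \cite{Fr} and the decomposition along cuspidal supports \cite[III.3]{MW}, it is a sum of Taylor coefficients at $s=0$ of Eisenstein series induced from the $\chi'$. By the functional equations we may write $\Theta_\Phi=\sum_j\partial_j\mathcal E(\cF_j,s)|_{s=0}$, where $\cF_j\in I(\chi)$ and the $\partial_j$ are distinct monomials in the partial derivatives. The Weyl conjugates of $\chi$ are distinct on $T(\A_E)^1$, so that $\Theta^\chi=\sum_j\partial_j\cF_{j,s}|_{s=0}$. As $\Theta^\chi=\cF_\Phi$ lies in $I(\chi)$, no derivative occurs, and the remaining section is $\cF_\Phi$.
\end{proof}

\subsection{Whittaker coefficients}

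Let $v$ be a split place. Put $w_*=\epsilon\dot w$ and $\varphi^\vee(g)=\varphi(g^{-1})$. The local Bessel distribution is
\[
J_v(\varphi)=\sum_f\cW_v(\pi_{\chi,v}(\varphi^\vee)f)\,\overline{\cW_v(\pi_{\chi,v}(w_*)f)},
\]
where $f$ runs over an orthonormal basis of $\pi_{\chi,v}$. Put $J_S=\bigotimes_{v\in S}J_v$. We call a pair $(\varphi^S,\Phi^S)$ of functions outside $S$ \emph{basic} if its components are $(\varphi_0,\Phi_0)$, except possibly at one inert place, where they are $(\varphi_\theta,\Phi_\theta)$.

\begin{lemma}\label{L:WE}
There is a sign $\varepsilon$ such that, for all $\varphi_S\in\cS(G(F_S))$ and all basic pairs, $\Phi=\varphi_S\otimes\Phi^S$ satisfies
\[
W(\mathcal E(\cF_\Phi))=\frac{\varepsilon}{2^rL^S(1,\pi_\chi,\Ad)}\cdot\hat\varphi^S(\pi_\chi)\,J_S(\varphi_S).
\]
\end{lemma}

\begin{proof}
We may assume that $\varphi_S$ is a pure tensor. Then $\cF_\Phi=(2L^S(1,\eta))^{-r}\prod_v\cF_v$, where $\cF_v$ is the local version of the double integral in \eqref{E:section}. By the Casselman--Shalika formula \cite{CS} and \eqref{E:Ad},
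\[
W(\mathcal E(\cF_\Phi))=\frac1{2^rL^S(1,\pi_\chi,\Ad)}\prod_{v\notin S}\cF_v(1)\prod_{v\in S}\int_{N(E_v)}\cF_v(\dot wn)\overline{\psi_N(n)}\,dn.
\]
For split $v\notin S$ we have $\cF_v(1)=1$. For inert $v$ we have $T(E_v)=T(F_v)T(\o_{E_v})$, so Proposition \ref{P:FL}(2) gives $\cF_v(1)=\sgn(x_0)\hat\varphi_v(\pi_{\chi,v})$.

Let $v\in S$. The operator $\varphi_v^\vee$ on $I(\chi_{1,v})$ has the kernel
\[
k(g_1,g_2)=\sum_f(\varphi_v^\vee\cdot f)(g_1)\overline{f(g_2)}=\int_{T(F_v)}\int_{N(F_v)}\varphi_v(g_2^{-1}ntg_1)\,(\chi_{1,v}\delta_{B(F_v)}^{1/2})(t)^{-1}\,dn\,dt.
\]
By \eqref{E:iota}, $\cF_v(g_1,g_2)=k(g_1,g_2\dot w)$. The functional $\cW_v$ kills the non-generic constituents of $I(\chi_{1,v})$, and conjugation by $\epsilon$ inverts $\psi_N$. Therefore
\[
J_v(\varphi_v)=\iint k(\dot wn_1,\dot wn_2\epsilon\dot w)\overline{\psi_N(n_1)}\psi_N(n_2)\,dn_1\,dn_2
=\chi_{1,v}(\epsilon)\int_{N(E_v)}\cF_v(\dot wn)\overline{\psi_N(n)}\,dn.
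\]
We take for $\varepsilon$ the product of the signs $\sgn(x_0)$ and $\chi_{1,v}(\epsilon)$.
\end{proof}

\section{Proof of Main Theorem}

\subsection{An auxiliary place}

Choose a finite split place $v_0$ at which $\psi$ has order zero and $\chi_{1,v_0}$ is unramified with trivial stabilizer in the Weyl group. This is possible by \eqref{E:CM} and Hecke's equidistribution theorem. Then $I(\chi_{1,v_0})$ is irreducible. We take $S$ containing $v_0$ and put $S'=S\smallsetminus\{v_0\}$.

Let $\mathrm I\subset G(F_{v_0})$ be the standard Iwahori subgroup. For a dominant coweight $\nu$, let $\varphi_{v_0}^\nu$ be the characteristic function of $\mathrm I\varpi^{-\nu}\mathrm I$. It is supported in $N^-TN$. If $\pi_{v_0}$ is an irreducible representation, then its space of $\mathrm I$-fixed vectors is isomorphic to the $T(\o)$-fixed part of its Jacquet module. Under this isomorphism $(\varphi^\nu_{v_0})^\vee$ acts as $\varpi^\nu$, up to a power of $q$ depending only on $\nu$. So a matrix coefficient of this operator is an exponential polynomial in $\nu$. Apart from that power of $q$, its exponents lie in the Weyl orbit of the unramified character from which $\pi_{v_0}$ is induced.

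\begin{lemma}\label{L:v0}
We have $J_{v_0}(\varphi_{v_0}^\nu)\neq0$ for some $\nu$.
\end{lemma}

\begin{proof}
The space $V=I(\chi_{1,v_0})^{\mathrm I}$ is a sum of eigenlines for the operators $(\varphi^\nu_{v_0})^\vee$, with distinct eigencharacters indexed by the Weyl group. All these characters occur in the Casselman--Shalika formula for the spherical vector. Hence $\cW_{v_0}$ is non-zero on each line. Now $J_{v_0}(\varphi^\nu_{v_0})=\cW_{v_0}((\varphi_{v_0}^\nu)^\vee f_*)$, where $f_*\in V$ represents the functional $f\mapsto\cW_{v_0}(w_*f)$. This functional is non-zero on the spherical vector, so $f_*\neq0$.
\end{proof}

\subsection{An averaged formula}

Let $\Pi$ be the set of irreducible constituents $\pi$ of the generic cuspidal spectrum of $G$ with the following properties:
\begin{itemize}
\item $\pi_v\simeq\pi_{\chi,v}$ for $v\in S$;
\item $\pi$ is spherical outside $S$, and $\cH_E^S$ acts on its spherical vectors, through $b$, as it does on those of $I(\chi)$.
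\end{itemize}
This set is finite, since the level and the archimedean component are fixed. For $\pi\in\Pi$, identify the vectors spherical outside $S$ isometrically with $\bigotimes_{v\in S}\pi_{\chi,v}$. By the uniqueness of Whittaker functionals and \cite{CS}, there is a constant $C_\pi>0$ such that
\begin{equation}\label{E:Cpi}
|W(f)|^2=C_\pi\prod_{v\in S}|\cW_v(f_v)|^2.
\end{equation}

\begin{prop}\label{P:avg}
For every basic pair $(\varphi^S,\Phi^S)$,
\[
\sum_{\pi\in\Pi}C_\pi\,\hat\varphi^S(\pi)=\frac{\varepsilon\,\Delta_G^S}{2^rL^S(1,\pi_\chi,\Ad)}\cdot\hat\varphi^S(\pi_\chi).
\]
\end{prop}

\begin{proof}
{\bf Step 1.} Choose $\varphi_{S'}$ and $\xi_\infty$ with $J_{S'}(\xi_\infty\cdot\varphi_{S'})\neq0$. The functions $\varphi_{S'}\otimes\varphi^\nu_{v_0}\otimes\Phi^S$ are invariant under a group $K$ independent of $\nu$, and we may assume that $I(\chi)^K\neq0$. Let $\xi=\sum_j\xi_{j,\infty}\otimes\xi_j^S$ be given by Proposition \ref{P:isol}. Put
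\[
\Phi=\xi\cdot(\varphi_{S'}\otimes\varphi_{v_0}^\nu\otimes\Phi^S),\quad
\varphi=\sum_j(\xi_{j,\infty}\cdot\varphi_{S'})\otimes\varphi^\nu_{v_0}\otimes(b(\xi^S_j)\cdot\varphi^S),\quad
\varphi'_{S'}=\sum_j\hat\xi_j^S(\chi)\,\xi_{j,\infty}\cdot\varphi_{S'}.
\]
The distribution $J_{S'}$ factors through the map to the principal series, by the proof of Lemma \ref{L:WE}. Hence $J_{S'}(\varphi'_{S'})=J_{S'}(\xi_\infty\cdot\varphi_{S'})\neq0$.

The $*$-algebra $\mathcal A=C_c^\infty(G(F_{S'}))\otimes\cH_E^S$ acts on $\varphi$ and on $L^2(G(F)\backslash G(\A))$ through $1\otimes b$. It acts on $\Phi$ through the first factors of the groups $H(E_v)$, $v\in S'$, and through $\cH_E^S$. By Proposition \ref{P:FL}(1), Lemma \ref{L:RTF} applies term by term to $\zeta\cdot\varphi$ and $\zeta\cdot\Phi$ for $\zeta=\zeta_{S'}\otimes\zeta^S\in\mathcal A$. Together with Proposition \ref{P:SW} and Lemma \ref{L:WE}, it gives
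\begin{equation}\label{E:coef}
W(\zeta\cdot\Theta_\varphi)=\frac{\varepsilon\,\hat\varphi^S(\pi_\chi)}{2^rL^S(1,\pi_\chi,\Ad)}\,J_{v_0}(\varphi_{v_0}^\nu)\cdot\hat\zeta^S(\chi)\,J_{S'}(\zeta_{S'}\cdot\varphi'_{S'}).
\end{equation}

{\bf Step 2.} Let $\sigma$ be the irreducible $*$-representation of $\mathcal A$ on $\pi_{\chi,S'}$, where $\cH^S_E$ acts by the eigenvalues of $I(\chi)$. Let $P$ be the projection of $L^2(G(F)\backslash G(\A))$ onto its $\sigma$-isotypic part. We claim that \eqref{E:coef} remains true with $P\Theta_\varphi$ in place of $\Theta_\varphi$. Replace $\zeta$ by $\zeta_1*\zeta$ with $\zeta_1$ fixed. Then \eqref{E:coef} takes the form $\<\zeta\Theta_\varphi,y\>=\<\sigma(\zeta)x',y'\>$ for some $y\in L^2$ and $x',y'\in\sigma$. So in $L^2\oplus\sigma$ the closure of $\mathcal A\cdot(\Theta_\varphi,x')$ is orthogonal to $(y,-y')$. This closure is stable under the isotypic projection $P\oplus1$. The claim follows on letting $\zeta_1$ run through an approximate identity.

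The image of $P$ is cuspidal. Indeed, it consists of eigenvectors for the spherical Hecke algebra at a split place $v\notin S$, with unitary Satake parameter. The continuous spectrum has no such eigenvectors, because the parameter at $v$ varies in every family of Eisenstein series. A residual representation is a subquotient of a representation induced from a cuspidal representation with non-unitary central character, so its Satake parameters are not unitary.

Letting $\zeta$ also run through an approximate identity, we obtain
\begin{equation}\label{E:sum}
\sum_\pi J_\pi(\varphi'_{S'}\otimes\varphi^\nu_{v_0}\otimes\varphi^S)=\frac{\varepsilon\,\hat\varphi^S(\pi_\chi)}{2^rL^S(1,\pi_\chi,\Ad)}\,J_{v_0}(\varphi_{v_0}^\nu)\,J_{S'}(\varphi'_{S'}).
\end{equation}
Here $J_\pi(\varphi)$ denotes the Whittaker coefficient of the projection of $\Theta_\varphi$ to $\pi$. The sum is over the finite set defined like $\Pi$, except that $\pi_{v_0}$ is only required to have an $\mathrm I$-fixed vector.

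{\bf Step 3.} For any $\varphi$, substituting $\epsilon\delta(n)\epsilon$ for $n$ and using \eqref{E:iota} gives
\[
\Theta_\varphi(g)=\int_{N_G(F)\backslash N_G(\A)}\sum_{\gamma\in G(F)}\varphi((nw_*)^{-1}\gamma g)\psi_N(n)\,dn.
\]
Hence $J_\pi(\varphi)=\sum_fW(\pi(\varphi^\vee)f)\overline{W(\pi(w_*)f)}$, where $f$ runs over an orthonormal basis of $\pi$. Each term of \eqref{E:sum} is therefore an exponential polynomial in $\nu$. Comparing exponents, we may discard the $\pi$ with $\pi_{v_0}\not\simeq I(\chi_{1,v_0})$. The remaining $\pi$ form the set $\Pi$. By \eqref{E:Cpi}, the term of $\pi\in\Pi$ equals
\[
C_\pi\,(\Delta_G^S)^{-1}\hat\varphi^S(\pi)\,J_{v_0}(\varphi_{v_0}^\nu)\,J_{S'}(\varphi'_{S'});
\]
here we use that $(\varphi^S)^\vee=\varphi^S$. By Lemma \ref{L:v0} we can cancel the last two factors.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

First take for $\varphi^S$ the unit element. Proposition \ref{P:avg} shows that $\Pi$ is non-empty. As the $C_\pi$ and the $L$-value are positive, $\varepsilon=1$, and
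\begin{equation}\label{E:mass}
\sum_{\pi\in\Pi}C_\pi=\frac{\Delta_G^S}{2^rL^S(1,\pi_\chi,\Ad)}.
\end{equation}

Let $\pi\in\Pi$. At the split places, $\pi_v\simeq\pi_{\chi,v}$ by definition. Let $v$ be inert and let $c_v(\pi)\in\hat G\rtimes\tau$ be the Satake parameter. Its square is the parameter of $\chi_v$, which is the central element $2\rho(-1)$. Hence $\Ad(c_v(\pi))^2=1$. By a theorem of Cartan, an automorphism of order at most $2$ of a simple Lie algebra of rank $r$ has trace at least $-r$. Equality holds only for the Chevalley involutions, and these are conjugate under the adjoint group. Proposition \ref{P:avg}, applied with $\varphi_\theta$ at $v$, and \eqref{E:mass} give
\[
\sum_{\pi\in\Pi}C_\pi\left(\tr\Ad(c_v(\pi))+r\right)=0.
\]
So every $\Ad(c_v(\pi))$ is a Chevalley involution, and $c_v(\pi)$ is conjugate to $z\hat w\rtimes\tau$ with $z$ central. Conjugation by $t\in\hat T$ multiplies $\hat w\rtimes\tau$ by $t^2$, so we may take $z=1$. Thus $\pi\simeq\pi_\chi$.

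Since the generic cuspidal spectrum is multiplicity free, $\Pi$ has one element. By \eqref{E:mass}, \eqref{E:Cpi}, and the first formula in \eqref{E:Iv}, the theorem holds for our set $S$ and for $f$ spherical outside $S$. The second formula in \eqref{E:Iv} and the uniqueness of Whittaker functionals extend it to all $f$ and all sufficiently large $S$. \qed

\section{Cuspidal data nearly equivalent to $\chi$}\label{S:CAP}

We prove Proposition \ref{P:noCAP}. As in the work of Kim and Shahidi \cite{KS}, we twist by a character so that an Eisenstein series cannot have a pole. All groups in this section are over $E$. Let $(M,\sigma)$ be as in (H). The Satake parameters of $\sigma$ are unitary at almost all places, and hence so is its central character $\omega$ on $Z=Z(M)^\circ$.

\subsection{Central characters}

Let $\mathfrak X$ be the tensor product with $\Q$ of the group of unitary Hecke characters of $E$, written additively. Give it a total order compatible with addition. For $\lambda\in X_*(T)$, let $x(\lambda)\in\mathfrak X$ be the class of $\chi\circ\lambda$. By \eqref{E:CM}, $x$ vanishes on no coroot. So it determines a positive system, and its stabilizer in the Weyl group is trivial.

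The pair $(\chi,\omega)$ defines a homomorphism from the idele class group to the maximal compact subgroup of $\hat T\times\hat Z$. Let $\Gamma$ be the closure of its image. By Hecke's equidistribution theorem, the images of the uniformizers outside any finite set of places are dense in $\Gamma$. Hence $\Gamma$ is covered by the graphs of the maps $\hat T\xrightarrow{w}\hat T\to\hat Z$, where $w$ runs over the Weyl group, and each connected component of $\Gamma$ lies in one of them. Replacing $\chi$ by a conjugate, we may assume that $\Gamma^\circ$ lies in the graph for $w=1$. That is,
\begin{equation}\label{E:central}
\omega^{-1}\cdot\chi|_Z\ \text{has finite order.}
\end{equation}
Suppose that $M=T$. If some component lies in the graph for $w$, then so does $\Gamma^\circ$. Then $w$ fixes $x$, so $w=1$. Thus $\sigma=\chi$. From now on we assume that $M\neq T$, and derive a contradiction.

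\subsection{Auxiliary $L$-functions}

According as $H$ is of type $A_r$, $D_r$, $E_6$, or $E_7$, let $H'$ be the split simply connected group of type $A_{r+1}$, $D_{r+1}$, $E_7$, or $E_8$. It has a maximal Levi subgroup $L$ with adjoint group $H$. Let $\varpi_0$ be the fundamental weight of the omitted simple root; it is a character of $L$. Let $M_1\subset L$ be the preimage of $M$, and $\sigma_1$ an irreducible cuspidal constituent of the pullback of $\sigma$ to $M_1(\A_E)$.

Let $\Sigma$ be the set of coroots $\beta$ of $H'$ with $\<\varpi_0,\beta\>=1$, and write $\bar\beta$ for the image of $\beta$ in $X_*(T)$. Partition $\Sigma$ into \emph{blocks} by congruence modulo the $\Q$-span of the coroots of $M$. Call a block \emph{large} if one of its elements pairs non-trivially with a root of $M$. A block which is not large has only one element $\beta$, and $\bar\beta$ takes values in $Z$. A large block contains two elements which differ by a coroot of $M$, so $x(\bar\beta)$ is not constant on it. Large blocks exist, since the $\bar\beta$ span $X_*(T)\otimes\Q$ and $M\neq T$.

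For a block $D$ and a unitary Hecke character $\mu$ of $E$, put
\[
L(s,D,\mu)=\prod_w\prod_{\beta\in D}\left(1-\mu(\varpi_w)\,\bar\beta(c_w(\sigma))\,q_w^{-s}\right)^{-1},
\]
where $w$ runs over the places of $E$ outside a large finite set. This converges absolutely for $\operatorname{Re}(s)>1$.

\begin{lemma}\label{L:pole}
If $L(s,D,\mu)$ is unbounded as $s\to1^+$, then the class of $\mu^{-1}$ in $\mathfrak X$ is the mean of the $x(\bar\beta)$, $\beta\in D$.
\end{lemma}

\begin{proof}
Let $M'\subset H'$ be the Levi subgroup whose coroots lie in the span of $D$ and the coroots of $M_1$. Then $M_1$ is a maximal Levi subgroup of $M'$. The remaining coroots of $M'$ are graded by $\varpi_0$, and $D$ is the part of degree one. Put $\sigma_\mu=\sigma_1\otimes(\mu\circ\varpi_0)$, and consider the global intertwining operator on the representation of $M'(\A_E)$ induced from $\sigma_\mu\otimes|\varpi_0|^s$. By the Gindikin--Karpelevich formula, its unramified factor is $L(s,D,\mu)$ times an Euler product which converges absolutely near $s=1$. The local intertwining operators at the other places do not vanish at any point. Hence the global operator has a pole at $s=1$.

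By Langlands' theory in relative rank one \cite[IV.3.12]{MW}, a pole at a real point $s>0$ occurs only if $N_{M'}(M_1)/M_1$ has a non-trivial element and this element fixes $\sigma_\mu$. The cocharacter $z=\sum_{\beta\in D}\beta$ takes values in the center of $M_1$ and in the derived group of $M'$, so that element inverts it. Thus the central character of $\sigma_\mu$, composed with $z$, has order at most $2$. By \eqref{E:central}, its class is $|D|\cdot[\mu]+\sum_{\beta\in D}x(\bar\beta)$.
\end{proof}

\subsection{Proof of Proposition \ref{P:noCAP}}

The set $\Sigma$ is stable under the Weyl group of $H$. Hence, with partial $L$-functions on both sides,
\begin{equation}\label{E:product}
\prod_DL(s,D,\mu)=\prod_{\beta\in\Sigma}L(s,\mu\cdot(\chi\circ\bar\beta)).
\end{equation}
If $D=\{\beta\}$ is not large, then $L(s,D,\mu)=L(s,\mu\cdot(\omega\circ\bar\beta))$, and $\omega\circ\bar\beta$ has class $x(\bar\beta)$.

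Let $m$ be the greatest value of $x(\bar\beta)$ for $\beta$ in a large block. Consider two lists of characters of class $m$. The first consists of the $\chi\circ\bar\beta$ for all $\beta\in\Sigma$ with $x(\bar\beta)=m$. The second consists of the $\omega\circ\bar\beta$ for those such $\beta$ which lie in no large block. The first list is longer, so some character $\mu^{-1}$ occurs in it more often than in the second. For this $\mu$, \eqref{E:product} shows that the product of the $L(s,D,\mu)$ over the large blocks has a pole at $s=1$. By Lemma \ref{L:pole}, the mean of $x(\bar\beta)$ over some large block equals $m$. This is impossible, since on a large block $x(\bar\beta)$ is at most $m$ and not constant. \qed

\section{Calculation of Kloosterman integrals}\label{S:FL}

We prove Proposition \ref{P:FL}. Until \S\,\ref{SS:transfer} we take $F=\FF_q((t))$ of large characteristic. Translating by $T_G(\o)$ on both sides, we may assume that $\psi(x)=\psi_0(\Res x\,dt)$ for a character $\psi_0$ of $\FF_q$. We follow Ng\^o's idea \cite{Ngo}: the two integrals are traces on the same cohomology group, they differ by an involution, and the involution is determined by deformation.

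\subsection{Kloosterman varieties}

Put $k=\overline{\FF}_q$, $\cK=k((t))$, $\cO=k[[t]]$, and $L_\nu=H(\cO)t^\nu H(\cO)$. Let $\lambda\in\{0,\theta\}$, so that $\bar L_0=L_0$ and $\bar L_\theta=L_\theta\cup L_0$. Let $\cI_\lambda$ be the intersection complex on $\bar L_\lambda$, shifted to be the constant sheaf in degree $0$ on $L_\lambda$. Its stalks on $\bar L_\theta\smallsetminus L_\theta$ lie in degrees less than $2(h-1)$. It has a unique $\iota$-equivariant structure which is trivial on $L_\lambda$.

For $a\in t^\mu T(\cO)$, put
\[
C(\lambda,a)=\{(n',n)\in(N(\cK)/N(\cO))^2\mid\iota(n')an\in\bar L_\lambda\},\qquad\cP(n',n)=\Res\,(u(n')+u(n))\,dt.
\]
Write $\cI_\lambda$ also for its pullback to $C(\lambda,a)$, and let $\cL_\cP$ be the Artin--Schreier sheaf of $\overline{\psi_0}\circ\cP$. The involution $\iota$ exchanges $n'$ and $n$, and acts on
\[
\mathrm H^*(\lambda,a)=\mathrm H_c^*(C(\lambda,a),\cI_\lambda\otimes\cL_\cP).
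\]

We use the dimension formulas for semi-infinite orbits \cite[Theorem 3.2]{MV}, \cite{NP}. The $n$ lying in $N^-(\cK)t^{-\beta}H(\cO)$ form a variety of dimension $\<\rho,\beta\>$, which is empty unless $\beta$ is a sum of positive coroots. For each such $n$, the $n'$ with $\iota(n')an\in L_\nu$ form a variety of dimension $\<\rho,\nu+\mu-\beta\>$, which is empty unless $\mu-\beta$ is a weight of the representation of $\hat G$ with highest weight $\nu$. Hence $C(\lambda,a)$ is empty unless
\[
\lambda+\mu=\sum_id_i\alpha_i^\vee\quad\text{with integers }d_i\geq0.
\]
Put $d=\sum_id_i$. The open stratum of $C(\lambda,a)$, lying over $L_\lambda$, has dimension at most $d$. For $\lambda=\theta$ its complement has dimension at most $d-(h-1)$.

\begin{prop}\label{P:sign}
The involution $\iota$ acts on $\mathrm H^*(\lambda,a)$ as $(-1)^d$.
\end{prop}

\subsection{Vanishing in the top degrees}

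\begin{lemma}\label{L:root}
Let $Y$ be an irreducible open subset of the open stratum, and fix an index $i$. Suppose that on $Y$ we have $u_j(n)\in\cO$ for all $j\neq i$, and that $u_i(n)\bmod\cO$ is determined by $u_i(n')\bmod\cO$. Then $n\in x_{\alpha_i}(\cK)N(\cO)$ for all $(n',n)\in Y$.
\end{lemma}

\begin{proof}
Let $N_l$ be the subgroup generated by the root subgroups of height at least $l$. We show by induction on $l\geq2$ that $n$ has a representative $x_{\alpha_i}(z)n_1$ with $n_1\in N_l(\cK)$. For $l=2$ this is the first assumption. Given such a representative, let $z_\beta$ be the coordinate of $n_1$ along a root $\beta$ of height $l$. We must show that $z_\beta\in\cO$.

Write $\beta=\gamma+\alpha_j$, where $\gamma\neq\alpha_i$ is a positive root. For $c\in k$, put $y=x_{-\gamma}(c)$. As $H$ is simply laced, $y^{-1}n_1y$ lies in $N(\cK)$, and $u_j(y^{-1}n_1y)=\pm cz_\beta$. Also
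\[
y'=x_{\alpha_i}(z)\,y\,x_{\alpha_i}(-z)=x_{-\gamma}(c)\,x_{\alpha_i-\gamma}(\pm cz),
\]
where the last factor is omitted if $\alpha_i-\gamma$ is not a root. This element lies in $N^-(\cK)$ and has no component along $-\alpha_i$. The identity
\[
\iota(n')an\cdot y=\left(\iota(n')\,ay'a^{-1}\right)\cdot a\cdot\left(x_{\alpha_i}(z)\,y^{-1}n_1y\right)
\]
defines a curve $c\mapsto(n'_c,n_c)$ in the open stratum, passing through $(n',n)$. Along it $u_i(n'_c)=u_i(n')$ and $u_j(n_c)=u_j(n)\pm cz_\beta$. For all but finitely many $c$ the point lies in $Y$. The assumptions then force $u_j(n_c)\equiv u_j(n)\bmod\cO$, whether or not $j=i$. Hence $z_\beta\in\cO$.
\end{proof}

\begin{lemma}\label{L:top}
If $d\geq1$, then $\mathrm H^l(\lambda,a)=0$ for $l\geq2d$. If $d\geq2$, then $\mathrm H^l(0,a)=0$ for $l\geq2d-1$.
\end{lemma}

\begin{proof}
For $\lambda=\theta$, the closed stratum contributes only in degrees less than $2d$. Subsets of the open stratum of dimension less than $d$ contribute only in degrees at most $2d-2$. So it is enough to consider a dense open subset $Y$ of a $d$-dimensional component of the open stratum, disjoint from the other components.

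Following Stevens \cite{St}, we average over the action $(n',n)\mapsto(s^{-1}n's,sns^{-1})$ of $T(\cO)$. It multiplies $u_j(n)$ by $s_j=\alpha_j(s)$ and $u_j(n')$ by $s_j^{-1}$. We may assume that $Y$ is stable under it, and that the pole orders of all $u_j(n)$ and $u_j(n')$ are constant on $Y$. Let $m_j\geq0$ be the larger of these two orders. The action factors through $A^r$, where $A=(\cO/t^M)^\times$ for some $M$.

Consider the Artin--Schreier sheaf of $s_j\mapsto\Res(s_ju_j(n)+s_j^{-1}u_j(n'))\,dt$ on $A$. If $m_j=1$, it is non-trivial, so its top cohomology vanishes. If $m_j\geq2$, the function is affine linear on the cosets of $1+t^{m_j-1}\cO$, and is non-constant on them outside a proper closed subset of $A$. Hence the top two cohomology groups vanish. Now pull $\cL_\cP$ back by the action map $A^r\times Y\to Y$. The cohomology of the pullback is $\mathrm H^*_c(A^r)\otimes\mathrm H_c^*(Y,\cL_\cP)$. Computing it by the projection to $Y$ instead, we find that
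\[
\mathrm H^l_c(Y,\cL_\cP)=0\qquad\text{for }l>2d-\min\Big(2,\sum_jm_j\Big).
\]
If all $m_j$ vanish, then Lemma \ref{L:root}, applied to $Y$ and $\iota(Y)$, shows that $Y$ is a point, so $d=0$. This proves the first assertion.

For the second, it remains to treat the case $\lambda=0$, $m_i=1$, and $m_j=0$ for $j\neq i$. Write $u_i(n)\equiv b/t$ and $u_i(n')\equiv b'/t$. Suppose that $bb'$ is constant on $Y$. Then one of $b$, $b'$ is determined by the other; by symmetry, say that $b$ is. Lemma \ref{L:root} gives $n\in x_{\alpha_i}(b/t)N(\cO)$. Since $an\in N^-(\cK)H(\cO)$, this forces $d\leq1$. So $bb'$ is non-constant. We repeat the averaging with the group $\GG_m$ of constants $s_i$. The direct image on $Y$ is the pullback by $bb'$ of the rank two Kloosterman sheaf, placed in degree $1$. That sheaf has geometric monodromy group $\mathrm{SL}_2$ \cite[Theorem 11.1]{Ka}, so its pullback has no $\mathrm H_c^{2d}$. Hence $\mathrm H^l_c(Y,\cL_\cP)=0$ for $l\geq2d-1$.
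\end{proof}

\subsection{Proof of Proposition \ref{P:sign}}

For units $f_1,\dots,f_r\in\cO^\times$, put $\cP_f=\sum_i\Res f_i\,(u_i(n')+u_i(n))\,dt$. Take $s\in T(\cO)$ with $\alpha_i(s)=f_i$. Conjugating both $n'$ and $n$ by $s$ gives an $\iota$-equivariant isomorphism
\begin{equation}\label{E:unit}
(C(\lambda,a),\cP_f)\simeq(C(\lambda,s^{-2}a),\cP).
\end{equation}
So it suffices to treat $(C(\lambda,t^\mu),\cP_f)$, and we may assume that the $f_i$ are polynomials.

Let $\cZ$ be the generalized affine Grassmannian slice of Braverman, Finkelberg, and Nakajima \cite[\S\,2]{BFN}, formed in $H_{\rm sc}$. It consists of the elements
\[
g=\iota(n')\,a\,n\in\overline{H_{\rm sc}[t]\,t^\lambda\,H_{\rm sc}[t]}
\]
such that $n'$, $n$, and $t^{-\mu}a$ are power series in $t^{-1}$ with constant term $1$. It is an affine scheme of finite type \cite{BFN}, \cite{MuW}. The map $(g_0,g)\mapsto g_0g$ from $H_{\rm sc}(\cO/t^M)\times\cZ$ to the Schubert variety of $\lambda$ is smooth for large $M$. This follows by the argument of Muthiah and Weekes \cite[\S\,3]{MuW}. Namely, over a square-zero extension, lift $g_0$ arbitrarily, and lift $g$ so that $g_0g$ has the prescribed image. Then move the lift into $\cZ$ by elements of $N^-[t]$ and $T[t]$ on the left and of $N[t]$ on the right, all congruent to $1$, and absorb the left factors in $g_0$. In particular the open stratum of $\cZ$ is dense. It has a smooth model over $\mathbb Z$ \cite{MuW}, of relative dimension $2d$ \cite{BFN}. Hence $\cI_\lambda[2d]$ is a perverse sheaf on $\cZ$.

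On $\cZ$ we have $a=t^{-\lambda}\prod_i\alpha_i^\vee(Q_i)$, where $Q_i$ is a monic polynomial of degree $d_i$; up to a power of $t$, it is a principal minor of $g$. This defines an affine morphism $p:\cZ\to\mathbf A^d$. The coefficient of $t^{-1}$ in $\sum_if_i\,(u_i(n')+u_i(n))$ is a regular function on $\cZ$, which we also call $\cP_f$. The involution $\iota$ of $\cZ$ preserves $p$ and $\cP_f$. (For $\lambda=0$, this function and this involution are studied in \cite{BDF}.)

The elements $n'$ and $n$ are rational in $t$. An element of $N(k(t))$ with value $1$ at infinity is the same as a collection of principal parts at finitely many points $z\in k$. The condition on $g$ is local at each $z$, and $\cP_f$ is the sum of the local residues. Hence, compatibly with $\iota$, $\cI_\lambda$, and $\cP_f$,
\begin{equation}\label{E:fact}
p^{-1}(Q)\simeq C(\lambda,a)_0\times\prod_{z\neq0}C(0,a)_z,
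\end{equation}
where the subscript $z$ means that we use the field $k((t-z))$. The invariant $d$ of the factor at $z$ is the order of vanishing of $\prod_iQ_i$ at $z$.

Let $U\subset\mathbf A^d$ be the open set where $\prod_iQ_i$ is prime to $\prod_if_i$. It contains $Q^0=(t^{d_i})_i$, whose fiber is $C(\lambda,t^\mu)$. Over $U$, the isomorphism \eqref{E:unit} applies to each factor in \eqref{E:fact}. By Artin's vanishing theorem,
\[
\mathcal R=Rp_!(\cI_\lambda\otimes\cL_{\cP_f})[2d]\big|_U
\]
lies in ${}^pD^{\geq0}(U)$. So does its direct summand $\mathcal R^-$ on which $\iota$ acts as $-(-1)^d$. We show that $\mathcal R^-=0$ by induction on $d$, first for $\lambda=0$ and then for $\lambda=\theta$. If $d=0$, then $C(\lambda,a)$ is one point of the open stratum and there is nothing to prove.

Let $\lambda=0$ and $d=1$. A computation in $\mathrm{SL}_2$ shows that $C(0,a)$ is a hyperbola $bb'=\text{const}\neq0$, with $\cP=b+b'$ and $\iota(b',b)=(b,b')$. The function $\cP$ identifies the quotient by $\iota$ with $\mathbf A^1$, on which the Artin--Schreier sheaf has no cohomology. Hence $\iota$ acts as $-1$.

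Let $\lambda=0$ and $d\geq2$. By induction, \eqref{E:fact}, and the K\"unneth formula, $\mathcal R^-$ is supported on the curve where $\prod_iQ_i$ has a single root. An object of ${}^pD^{\geq0}$ supported on a curve has stalks in degrees at least $-1$. By Lemma \ref{L:top}, the stalks of $\mathcal R$ on this curve vanish in those degrees. So $\mathcal R^-=0$.

Let $\lambda=\theta$ and $d\geq1$. By induction and the case $\lambda=0$, $\mathcal R^-$ is supported at $Q^0$. Its stalk there lies in degrees at least $0$, and vanishes by Lemma \ref{L:top}. \qed

\subsection{Traces of Frobenius}\label{SS:traces}

We prove part (2) of Proposition \ref{P:FL}, and part (1) for $\xi=1$. Let $\Fr$ be the Frobenius of $G$. By the geometric Satake equivalence for unramified groups \cite[Appendix]{Zhu}, the trace of $\Fr$ on $\cI_\lambda$ is the function $\varphi_\lambda$. The factor $(-1)^h$ in $\hat\varphi_\theta$ is the scalar by which $\delta$ acts on the highest root vector. For the split group $H$, the trace on the stalk of $\cI_\theta$ at $1$ is $\kappa$ \cite{Lu}. Taking the constant term of the Satake transform for $H$, we get
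\begin{equation}\label{E:vol}
\operatorname{vol}(N(F)\cap L_\theta)+\kappa=rq^{h-1}.
\end{equation}

The fixed points of $\iota\Fr$ in $H(\cK)$ form $X(F)$. We claim that the trace of $\iota\Fr$ on $\cI_\theta$ is $\mathbb I_\theta+\kappa\,\mathbb I_0$ (compare \cite{LY}). By Lang's theorem $X(\o)$ is one $H(\o_E)$-orbit, so it is enough to look at $y=1$, in the coordinate $y=\dot wx$. In this coordinate $\iota\Fr$ is the Frobenius of $H$ followed by inversion. The map $Y\mapsto\exp(Y/t)$ identifies the closure of the minimal nilpotent orbit with a neighborhood of the base point in the Schubert variety of $\theta$ (see \cite{MOV}), and turns inversion into $Y\mapsto-Y$. The latter is part of an action of the connected group $\GG_m$, so it acts trivially on the stalk at $0$. This proves the claim.

Let $a\in T_G(F)$. If $a\cdot n\in L_\nu$, then $\sgn(\tilde a\cdot n)=(-1)^{\<\rho,\mu+\nu\>}$. Hence $\Phi_\lambda(\tilde a\cdot n)$ is $(-1)^d$ times the trace of $\iota\Fr$ on $\cI_\lambda$ at $a\cdot n$. The Grothendieck--Lefschetz formula and Proposition \ref{P:sign} give
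\[
\Omega(\Phi_\lambda,a)=(-1)^d\tr(\iota\Fr\mid\mathrm H^*(\lambda,a))=\tr(\Fr\mid\mathrm H^*(\lambda,a))=\Omega(\varphi_\lambda,a).
\]

For part (2), the map $n\mapsto y=\bar n^{-1}n$ identifies $N(F)\backslash N(E)$ with $N'=\{y\in N(E)\mid\bar yy=1\}$, and $x_0\cdot n=x_0y$. The set $N'\cap L_0$ has volume $1$, which settles $\lambda=0$. For $\lambda=\theta$ the integral is
\[
(-1)^{h-1}\sgn(x_0)\left(\operatorname{vol}(N'\cap L_\theta)+\kappa\right).
\]
By \cite[\S\,7]{NP}, $N(\cK)\cap L_\theta$ is the disjoint union of the double cosets $N(\cO)x_\beta(c/t)N(\cO)$ with $\beta>0$ and $c\in k^\times$. Modulo a deep congruence subgroup of $t^{-\rho^\vee}N(\cO)t^{\rho^\vee}$, each of them is an orbit of a connected unipotent group. It is thus an affine space, of dimension independent of $c$. It is stable under $y\mapsto\bar y$ if $c^q=c$, and under $y\mapsto\bar y^{-1}$ if $c^q=-c$, and not otherwise. Each equation has $q-1$ solutions. Counting points, we get $\operatorname{vol}(N'\cap L_\theta)=\operatorname{vol}(N(F)\cap L_\theta)$. Now \eqref{E:vol} gives part (2).

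\subsection{Hecke operators}

We deduce part (1) for all $\xi$ by a global argument. Let $\dot F=\FF_q(t)$ and $\dot E=\FF_{q^2}(t)$, with the additive character defined by $dt$. Then $E/F$ is the completion at the place $0$.

We first find a split place $v_1$ and a supercuspidal function $\varphi_{v_1}$ with $\Omega(\varphi_{v_1},\cdot)\neq0$. Let $q_1$ be the order of the residue field at $v_1$. Consider the functions on $H(\FF_{q_1})$ which transform by a generic character under $N^-$ on the left and $N$ on the right. They form a space of dimension $q_1^r$, and those vanishing on the big cell form a subspace of dimension $q_1^r-(q_1-1)^r$. The Bessel functions of the generic cuspidal representations are linearly independent in this space. By Deligne--Lusztig theory for a Coxeter torus, their number is at least a constant times $q_1^r$. So for large $q_1$ one of them is non-zero on the big cell. We inflate it to $H(\o_{v_1})$, extend it by zero, and translate it on both sides by $\rho^\vee(\varpi)^{-1}$.

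Fix $\xi$ and $a_0\in T_G(F)$. By weak approximation, choose $a\in T_G(\dot F)$ close to $a_0$ at $0$, with $\Omega(\varphi_{v_1},a)\neq0$. Let $S\not\ni0$ be a finite set containing $\infty$, $v_1$, another split place $v_2$, and all places other than $0$ where $a$ is not a unit. At $v\in S\smallsetminus\{v_1\}$, take matching functions supported in the big cell whose Kloosterman integral is the characteristic function of a small neighborhood of $a$. At $v_1$ take $\Phi_{v_1}=\varphi_{v_1}$. At $0$ take $(\varphi_\lambda,\Phi_\lambda)$, and elsewhere take $(\varphi_0,\Phi_0)$. Put
\[
D(\zeta)=W(\zeta\cdot\Theta_\Phi)-W(b(\zeta)\cdot\Theta_\varphi)\qquad(\zeta\in\cH^S_{\dot E}).
\]
By Lemma \ref{L:RTF} and \S\,\ref{SS:traces}, $D$ vanishes on the subalgebra generated by the split places.

Because of $v_1$, both $\Theta_\Phi$ and $\Theta_\varphi$ are cusp forms. So $D$ is a finite linear combination of characters of $\cH_{\dot E}^S$. V.~Lafforgue \cite{La} attaches to every cuspidal eigensystem, on $H$ over $\dot E$ or on $G$ over $\dot F$, an $\ell$-adic Galois parameter compatible with the Satake parameters. Hence each of these characters is given by the Frobenius classes of a continuous homomorphism from the Galois group of $\dot E$ to $\hat G$. The places of $\dot E$ split over $\dot F$ have density one. By Chebotarev's theorem, distinct characters therefore remain distinct on the subalgebra, and so $D=0$.

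Take $\zeta=\xi$, and expand $D(\xi)$ as a finite sum over $T_G(\dot F)$. If the neighborhood at $v_2$ is small enough, only $a$ contributes. Thus $\Omega(\xi\cdot\Phi_\lambda,a)=\Omega(b(\xi)\cdot\varphi_\lambda,a)$. Both sides are locally constant, so the same holds at $a_0$.

\subsection{Transfer to characteristic zero}\label{SS:transfer}

We use the transfer principle of Cluckers and Loeser \cite{CL}, as is done for $\GL_n$ in \cite[\S\,10]{CHL}. It says that, in large residue characteristic, an identity between integrals of constructible exponential functions, with parameters in the field and in $\mathbb Z$, holds over a $p$-adic field if and only if it holds over the Laurent series field with the same residue field. We must write Proposition \ref{P:FL} as finitely many such identities.

Take as parameters a unit whose square root generates $E$, a scalar by which the additive character is twisted, and the element $a$. The functions $\Phi_\lambda$ are constructible. So are the $\varphi_\lambda$, since by Macdonald's formula they are combinations of characteristic functions of double cosets whose coefficients are fixed Laurent polynomials in $q$. This takes care of part (2).

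For part (1), let $\xi$ run over the operators with Satake transform $\sum_we^{w\nu}$, where $w$ ranges over the Weyl group and the coweight $\nu$ is a further parameter. These operators span $\cH_E$, and $b(\xi)$ has Satake transform $\sum_we^{w\nu+\delta w\nu}$. Let $V$ be a function on $H(E)$ or on $G(F)$ which is $\psi_N$-equivariant on the left and spherical on the right. Let $V^\natural$ be the function on coweights which equals $(\delta_B^{-1/2}V)(\varpi^\nu)$ for dominant $\nu$ and is anti-invariant under the $\rho^\vee$-shifted action of the relative Weyl group. If a Hecke operator $\xi'$ has Satake transform $\sum_je^{\nu_j}$, then
\[
(\xi'\cdot V)(1)=\sum_jV^\natural(\nu_j).
\]
For Hecke eigenfunctions this is the Casselman--Shalika formula \cite{CS}. It follows for all $V$, since both sides involve only finitely many values of $V$. We apply it to $V(g)=\Omega(g\cdot\Phi_\lambda,a)$ and $V(g)=\Omega(g\cdot\varphi_\lambda,a)$. Each side of part (1) becomes a sum of a fixed number of integrals of constructible exponential functions of the parameters. The transfer principle now gives a bound $p_0$ depending only on $H$, and Proposition \ref{P:FL} is proved. \qed

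\end{document}
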